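\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title[Characteristic polynomials of random symmetric matrices]{Random symmetric matrices, invariant subspaces, and irreducible characteristic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
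We consider symmetric matrices whose entries above the diagonal are independent integers with a common distribution. We prove unconditionally that the characteristic polynomial is irreducible with probability tending to one, provided that the distribution is close to uniform modulo a product of four odd primes. This covers the uniform distribution on any $10^6$ or more consecutive integers. For every non-constant distribution, and in particular for random graphs, we prove that with probability tending to one all eigenvalues have degree at least a constant times the size of the matrix.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we investigate how the characteristic polynomial of a random symmetric integer matrix factors over $\bQ$. We begin by fixing the model. Let $\mu$ be a probability measure on $\bZ$ which is not a point mass. Let $A$ be a symmetric $n\times n$ matrix whose entries above the diagonal are independent with law $\mu$. The diagonal entries are arbitrary integers. All our estimates are uniform in them, so they may also be random and independent of the other entries. We write $\chi_A=\det(t-A)$. The basic question is whether $\chi_A$ is irreducible with probability tending to $1$ as $n\to\infty$.

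For matrices of independent signs, with no symmetry, irreducibility was conjectured by Babai and by Vu and Wood, see \cite{E}. Eberhard \cite{E} proved it under the extended Riemann hypothesis. He also gave an unconditional proof for independent entries which are exactly uniform modulo a product of four primes, and he raised the symmetric case. Ferber, Jain, Sah and Sawhney \cite{FJSS} then treated symmetric sign matrices, again under the extended Riemann hypothesis. Without that hypothesis, factors of low degree can be excluded by a union bound over algebraic integers, as in the work of O'Rourke and Wood \cite{OW}. The number of candidates of degree $k$ is more than exponential in $k^2$, so even an exponentially small bound for each candidate reaches only degrees below $\sqrt n$.

For polynomials with independent coefficients much more is known. Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK}, building on \cite{BK}, excluded factors of degree up to a constant times $n$ for every non-constant finitely supported distribution. They proved irreducibility when the coefficients are uniform on at least $35$ consecutive integers, given that the constant term is non-zero. Our aim is to prove both kinds of statement for symmetric matrices.

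The two main results are in \S\ref{sec-Z}. Write $\hat\mu(x)=\sum_a\mu(a)e^{2\pi iax}$. In Theorem \ref{thm-irred} we show that $\chi_A$ is irreducible with probability tending to $1$ whenever
\begin{equation}\label{flat}
\sum_{\xi=1}^{P-1}|\hat\mu(\xi/P)|\leq \frac1{100}
\end{equation}
for some product $P$ of four distinct odd primes. This holds for the uniform measure on any interval of at least $10^6$ integers, and for all large convolution powers of any $\mu$. In Theorem \ref{thm-linear} we show that for every $\mu$ there is $c>0$ such that
\begin{equation}\label{linear}
\Pr(\text{all irreducible factors of $\chi_A$ have degree at least $cn$})\to1.
\end{equation}
Neither result uses an unproved hypothesis. For sign matrices and for adjacency matrices of random graphs we obtain \eqref{linear}, but we do not obtain irreducibility.

Both results rest on an estimate over finite fields, Theorem \ref{thm-div}. In its simplest form it reads as follows. Let $p$ be an odd prime modulo which $\mu$ is not constant, and let $\pi\in\bF_p[t]$ be irreducible of degree $d\leq cn$. Then
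\[
\Pr(\pi\text{ divides }\chi_A\bmod p)=p^{-d}\bigl(1+O(p^{-d}+e^{-cn})\bigr).
\]
The point is that $d$ may be proportional to $n$. Factors of small degree were studied for non-symmetric matrices in \cite{LMN,E,CY}, and linear factors for symmetric matrices in \cite{FJSS}.

Let us indicate the method. We count invariant subspaces of $A\bmod p$ with a prescribed module structure. This is the moment method of Wood \cite{W}, applied to modules over a polynomial ring as in \cite{CY}, except that our modules grow with $n$. The matrices which act in a given way on a subspace $W$ form an affine space, and Poisson summation expresses its probability as a sum over the orthogonal space $L_W$. We then let $W$ vary and ask how often a fixed matrix lies in $L_W$. This passage between two orthogonal families is familiar from Springer theory; for symmetric matrices see \cite[\S2.2]{CVX}. It reduces the problem to a weighted count of symmetric matrices of given rank. The final step, from four primes to $\bQ$, follows the strategy of \cite{BK,BKK}, which goes back to the theorem of Pemantle, Peres and Rivin on four random permutations \cite{PPR}.

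Here is the plan. In \S\ref{sec-geom} we define the orthogonal families and bound their fibers. In \S\ref{sec-moments} we compute the expected number of invariant subspaces. In \S\ref{sec-modp} we derive the statistics of irreducible factors modulo several primes at once. In \S\ref{sec-Z} we prove the main theorems, and \S\ref{sec-ex} contains examples.

Throughout, $n$ is assumed to be large. Unless we say otherwise, the constants implied by $O$ and $\ll$, and the constant $c>0$, may depend on $\mu$ and on the primes under consideration. The value of $c$ may change from line to line.

\section{Subspaces and symmetric matrices over a finite field}\label{sec-geom}

This section contains the linear algebra that we need. We fix an odd prime $p$ and equip $V=\bF_p^n$ with the standard dot product. The main estimate is Lemma \ref{lem-fiber}.

\subsection{Isometric embeddings}
Let $M$ be an $\bF_p$-vector space of dimension $m$ with a symmetric bilinear form $G$. The \emph{corank} of $G$ is the dimension of its radical. We write $\Emb(M,G)$ for the set of injective linear maps $F:M\to V$ with $Fx\cdot Fy=G(x,y)$. By Witt's theorem the orthogonal group of $V$ is transitive on this set. Hence, if $F$ is uniform in $\Emb(M,G)$ and $M_0\subset M$, then $F|_{M_0}$ is uniform in $\Emb(M_0,G|_{M_0})$.

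We will use freely that a $b$-dimensional space has between $p^{a(b-a)}$ and $2p^{a(b-a)}$ subspaces of dimension $a$. A subspace is called \emph{isotropic} if the form vanishes identically on it.

\begin{lemma}\label{lem-emb}
\hspace{2em}
\begin{enumerate}
\item If $G$ has corank $z$ and $m+z\leq0.7n$, then
\[
|\Emb(M,G)|=p^{mn-m(m+1)/2}\bigl(1+O(e^{-cn})\bigr).
\]
\item For every $m$, the number of isotropic subspaces of $V$ of dimension $m$ is $\ll p^{m(n-m)-m(m+1)/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a quadratic polynomial on a $d$-dimensional affine space whose quadratic part has rank $r$. By the evaluation of Gauss sums, it takes each value $p^{d-1}(1+\epsilon)$ times, with $|\epsilon|\leq p^{1-r/2}$.

Choose an orthogonal basis of $M$ and pick the images of its vectors one at a time. Suppose that the first $j$ images span $W_j$. The radical of $W_j$ has dimension $z_j\leq z$. The next image lies in a prescribed coset of $W_j^\perp$ and has prescribed norm. The form on $W_j^\perp$ has rank $n-j-z_j$, and at most $p^{z_j}$ vectors of the coset lie in $W_j$. In case (1) there are therefore $p^{n-j-1}(1+O(p^{-0.15n}))$ choices, and we multiply over $j<m$.

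For (2) take $G=0$; we may assume that $m\leq n/2$. There are at most $p^{n-j-1}(1+p^{1-(n-2j)/2})$ choices at step $j$, and the product of the second factors is bounded. Now divide by $|GL_m(\bF_p)|\geq p^{m^2}/2$.
\end{proof}

\subsection{Two pairs of orthogonal families}
We identify the space $\Sym_n$ of symmetric matrices over $\bF_p$ with its dual by the trace form. For a subspace $W\subset V$ of dimension $m$, put
\[
K_W=\{B\in\Sym_n\mid BW=0\}.
\]
This space is spanned by the matrices $xy^T+yx^T$ with $x,y\in W^\perp$. Its orthogonal complement is thus
\[
L_W=\{N\in\Sym_n\mid x^TNy=0\text{ for all }x,y\in W^\perp\},
\]
and we have
\begin{equation}\label{dimL}
\dim L_W=mn-m(m-1)/2.
\end{equation}

When $W$ is isotropic we also use $K_W'=\{B\in\Sym_n\mid BW\subset W\}$. Its orthogonal complement $L_W'$ is spanned by the matrices $wx^T+xw^T$ with $w\in W$ and $x\in W^\perp$. Consequently
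\begin{equation}\label{dimL'}
\dim L'_W=m(n-m)-m(m-1)/2,\qquad L_W'\subset L_W\cap K_W.
\end{equation}

We record one more fact. Suppose that the rows of $N\in\Sym_n$ indexed by $I$ form a basis of its row space, and let $R$ be the matrix of these rows. Then the principal submatrix $N_{II}$ is invertible and $N=R^TN_{II}^{-1}R$. So
\begin{equation}\label{rows}
\text{$N$ is determined by $I$ and by the rows indexed by $I$.}
\end{equation}
In particular, at most $n^\rho p^{\rho n}$ matrices in $\Sym_n$ have rank $\rho$.

\subsection{The fibers over a fixed matrix}

\begin{lemma}\label{lem-fiber}
Let $m=\dim M\leq0.55n$, assume that $\Emb(M,G)$ is non-empty, and let $W$ be the image of a uniform element $F$ of it. Let $N\in\Sym_n$ have rank $\rho\geq1$.
\begin{enumerate}
\item If $\rho>2m$, then $N\notin L_W$. If $\rho\leq0.4n$, then
\[
\Pr(N\in L_W)\ll p^{-\rho(n-m-\rho)/2}.
\]
\item If $G$ has corank at most $n/10$, then $\Pr(N\in L_W)\ll p^{-\rho n/100}$.
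\item If $G=0$, then $\Pr(N\in L'_W)\ll p^{-\rho n/100}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $N\in L_W$. Then $W^\perp$ is isotropic for the form $N$, so $\dim(W^\perp+\ker N)\leq n-\rho/2$. Taking orthogonal complements we get
\[
\dim(W\cap\Img N)\geq s:=\lceil\rho/2\rceil.
\]
Thus $\rho\leq2m$, and $F$ maps some $s$-dimensional subspace $M_0$ into $\Img N$. There are $\ll p^{s(m-s)}$ subspaces $M_0$, and $p^{s\rho}$ linear maps from $M_0$ to $\Img N$. If $\rho\leq0.4n$, Lemma \ref{lem-emb}(1) applies to $M_0$ whatever its corank. We obtain
\[
\Pr(N\in L_W)\ll p^{s(m-s)+s\rho-sn+s(s+1)/2}\leq p^{-s(n-m-\rho)}.
\]
This proves (1). Since $n-m-\rho\geq n/20$, it also proves (2) and (3) for $\rho\leq0.4n$. From now on let $\rho>0.4n$.

We prove (2). Let $j=\lfloor0.19n\rfloor$ and let $X$ be a uniform $n\times j$ matrix. For $B\in\Sym_j$ of rank $h$, the quadratic form $X\mapsto\operatorname{tr}(BX^TNX)$ has rank $h\rho$. Fourier inversion on $\Sym_j$ gives
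\[
\Pr(X^TNX=0)\leq p^{-j(j+1)/2}\sum_{h\geq0}j^hp^{hj}p^{-h\rho/2}\ll p^{-j(j+1)/2}.
\]
Let $U$ be a uniform $m$-dimensional subspace of $V$. A uniform linearly independent $j$-tuple in $U^\perp$ is a uniform linearly independent $j$-tuple in $V$, and at least half of all $j$-tuples are independent. Hence $\Pr(N\in L_U)\ll p^{-j(j+1)/2}$.

We compare $W$ with $U$. Let $z$ be the corank of $G$. The number of $F$ with a given image is at most the order of the isometry group of $G$, which is
\[
\ll p^{(m-z)(m-z-1)/2+zm}=p^{m(m-1)/2+z(z+1)/2}.
\]
By Lemma \ref{lem-emb}(1), the law of $W$ is $\ll p^{z(z+1)/2}$ times the law of $U$. Since $j(j+1)/2-z(z+1)/2\geq n^2/100$, we get (2).

For (3) we may assume that $m\geq\rho/2>n/5$. Fix $M_0\subset M$ of dimension $j=\lfloor n/5\rfloor$. If $N\in L'_W$, then $F(M_0)\subset\ker N$ by \eqref{dimL'}. By Lemma \ref{lem-emb}(1) this has probability
\[
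\ll p^{j(n-\rho)-jn+j(j+1)/2}\leq p^{-j\rho/2}\leq p^{-\rho n/100}.\qedhere
\]
\end{proof}

\section{The expected number of invariant subspaces}\label{sec-moments}

We now return to the random matrix $A$ and count its invariant subspaces modulo several primes simultaneously.

Let $\cP$ be a non-empty finite set of odd primes with product $P$. We call $\cP$ \emph{admissible} if $\mu$ is not supported on a single residue class modulo any $p\in\cP$. In that case $|\hat\mu(\xi/P)|<1$ for $0<\xi<P$. Any finite set of sufficiently large primes is admissible. We call $\cP$ \emph{flat} if \eqref{flat} holds. A flat set is admissible.

We regard $V_p=\bF_p^n$ as an $\bF_p[t]$-module on which $t$ acts by $A$. A symmetric bilinear form $G$ on a finite $\bF_p[t]$-module $M$ is \emph{compatible} if $G(tx,y)=G(x,ty)$. For such a pair we define the random variable
\[
X(M,G)=\#\{F\in\Emb(M,G)\mid F(tx)=AF(x)\text{ for all }x\in M\}.
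\]

\begin{thm}\label{thm-moments}
Let $\cP$ be admissible. There is $\theta\in(0,0.55]$ with the following properties, and if $\cP$ is flat we may take $\theta=0.55$.
\begin{enumerate}
\item For each $p\in\cP$ let $M_p$ be a module of dimension at most $\theta n$, with a compatible form $G_p$ of corank at most $n/10$. Then
\[
\bE\prod_{p\in\cP}X(M_p,G_p)=\bigl(1+O(e^{-cn})\bigr)\prod_{p\in\cP}|M_p|^{-1}.
\]
\item For $p\in\cP$ and $m\leq\theta n$, the expected number of isotropic submodules of $V_p$ of dimension $m$ is $\ll p^{-m}$.
\end{enumerate}
\end{thm}

\subsection{A weighted count of matrices of given rank}
For a tuple $N=(N_p)_{p\in\cP}$ with $N_p\in\Sym_n(\bF_p)$, put
\[
w(N)=\prod_{i<j}\Bigl|\hat\mu\Bigl(\sum_{p\in\cP}2(N_p)_{ij}/p\Bigr)\Bigr|.
\]
For a tuple $\rho=(\rho_p)$, let $|\rho|=\sum\rho_p$, and let $R(\rho)$ be the sum of $w(N)$ over all $N$ with $\rk N_p=\rho_p$ for every $p$.

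\begin{lemma}\label{lem-weight}
\hspace{2em}
\begin{enumerate}
\item If $\cP$ is flat, then $R(\rho)\leq(Pn)^{|\rho|}\,1.01^{|\rho|n}$.
\item If $\cP$ is admissible, there is $\delta>0$ such that $R(\rho)\leq\prod_pp^{(1/2-\delta)\rho_pn}$ whenever all $\rho_p\leq\delta n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose for each $p$ the indices of a basis of rows of $N_p$. This can be done in at most $n^{|\rho|}$ ways. Let $I$ be the union of these index sets. By \eqref{rows}, the tuple $N$ is then determined by its entries in the rows indexed by $I$. The diagonal entries in these rows take at most $P^{|\rho|}$ values. At most $|\rho|n$ pairs $i<j$ meet $I$, and summing over the entries at one such pair gives $\sum_{\xi=0}^{P-1}|\hat\mu(\xi/P)|\leq1.01$. The remaining factors of $w(N)$ are at most $1$. This proves (1).

We turn to (2). Let $\wt$ denote the number of non-zero entries above the diagonal. Choose $\beta\in(0,1)$ with $|\hat\mu(\xi/P)|\leq\beta^{|\cP|}$ for $0<\xi<P$. Then $w(N)\leq\prod_p\beta^{\wt(N_p)}$, so we can treat one prime at a time. Put $b=1+(p-1)\beta$, and note that $b<p$. It suffices to show that for each $\epsilon>0$ there is $\delta>0$ with
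\begin{equation}\label{oneprime}
\sum_{N\in\Sym_n,\ \rk N=\rho}\beta^{\wt(N)}\leq1+e^{3\epsilon\rho n}\,b^{\rho n/2}\qquad(1\leq\rho\leq\delta n).
\end{equation}

Choose $\kappa$ with $p\beta^\kappa\leq1/2$. By \eqref{rows}, the matrices with $\wt(N)\geq\kappa\rho n$ contribute at most $(n2^{-n})^\rho\leq1$. Next choose $\eta>0$ so that at most $e^{\epsilon n}$ vectors of $V_p$ have at most $\eta n+1$ non-zero entries.

Let $N$ have rank $\rho$ and weight less than $\kappa\rho n$. Call an index \emph{heavy} if its row has more than $\eta n$ non-zero entries off the diagonal, and \emph{light} otherwise. The set $H$ of heavy indices satisfies $|H|\leq2\kappa\rho/\eta$. Choose light rows, indexed by $I_0$, which form a basis of the span of all light rows. Complete them to a basis of the row space by heavy rows, indexed by $I_1$. Finally choose $I_2\subset I_1$ indexing a basis of the rows of the submatrix $N_{I_1\times H^c}$.

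Since $N$ is symmetric, its light columns span a space of dimension $|I_0|$. Therefore
\[
|I_2|\leq\min\{|I_0|,|I_1|\}\leq\rho/2.
\]
By \eqref{rows}, the matrix $N$ is determined by the following data.
\begin{itemize}
\item The sets $H,I_0,I_1,I_2$. There are at most $(n+1)^{(2\kappa/\eta+3)\rho}\leq e^{\epsilon\rho n}$ choices.
\item The rows indexed by $I_0$. There are at most $e^{\epsilon\rho n}$ choices.
\item The block $N_{I_1\times H}$, and the coefficients which express the rows of $N_{I_1\times H^c}$ in those of $N_{I_2\times H^c}$. There are at most $p^{\rho|H|+\rho^2}$ choices, which is at most $e^{\epsilon\rho n}$ if $\delta$ is small.
\item The block $N_{I_2\times H^c}$.
\end{itemize}
The positions in the last block correspond to distinct pairs $i<j$. So $\wt(N)$ is at least the number of its non-zero entries, and the weighted sum over this block is at most $b^{|I_2|n}\leq b^{\rho n/2}$. This gives \eqref{oneprime}.
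\end{proof}

\subsection{Proof of Theorem \ref{thm-moments}}
For each $p\in\cP$ let $K_p\subset\Sym_n(\bF_p)$ be a subspace with orthogonal complement $L_p$, and let $B_p\in\Sym_n(\bF_p)$. The expectation of $\exp(2\pi i\sum_p\operatorname{tr}(AN_p)/p)$ has absolute value $w(N)$. Poisson summation therefore gives
\begin{equation}\label{poisson}
\Bigl|\Pr\bigl(A\bmod p\in B_p+K_p\text{ for all }p\bigr)\prod_p|L_p|-1\Bigr|\leq\sum_{0\neq N\in\prod L_p}w(N).
\end{equation}

We prove (1). Let $F\in\Emb(M_p,G_p)$ have image $W$, put $m=\dim M_p$, and let $T$ be the matrix of $t$ on $M_p$. The map $B\mapsto BF$ on $\Sym_n$ has kernel $K_W$. It takes values in the space of $n\times m$ matrices $C$ for which $F^TC$ is symmetric. That space has dimension $mn-m(m-1)/2$, so by \eqref{dimL} it is the image. It contains $FT$, because $G_p$ is compatible. Thus the condition $AF=FT$ defines a coset of $K_W$. By Lemma \ref{lem-emb}(1) and \eqref{dimL},
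\[
|\Emb(M_p,G_p)|/|L_W|=p^{-m}\bigl(1+O(e^{-cn})\bigr).
\]

We now sum \eqref{poisson} over all tuples of embeddings. Let $W_p$ be the image of a uniform element of $\Emb(M_p,G_p)$. We are left to prove that
\begin{equation}\label{error}
\sum_{N\neq0}w(N)\prod_p\Pr(N_p\in L_{W_p})\ll e^{-cn}.
\end{equation}
We group the terms by the tuple of ranks $\rho\neq0$.

Suppose first that $\cP$ is flat and $\theta=0.55$. By Lemmas \ref{lem-fiber}(2) and \ref{lem-weight}(1), the tuple $\rho$ contributes
\[
\ll\bigl(Pn\cdot1.01^n\cdot3^{-n/100}\bigr)^{|\rho|}.
\]
Since $1.01<3^{1/100}$, we obtain \eqref{error}.

In the general case take $\theta=\min\{\delta/4,1/10\}$, with $\delta$ as in Lemma \ref{lem-weight}(2). By Lemma \ref{lem-fiber}(1), only ranks $\rho_p\leq2\theta n$ occur, and the tuple $\rho$ contributes
\[
\ll\prod_pp^{(1/2-\delta)\rho_pn-(1-3\theta)\rho_pn/2}\leq3^{-\delta|\rho|n/2}.
\]
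Again \eqref{error} follows, and (1) is proved.

For (2) we apply \eqref{poisson} with $K_p=K'_W$, imposing no condition at the other primes, and we sum over the isotropic subspaces $W$ of dimension $m$. By Lemma \ref{lem-emb}(2) and \eqref{dimL'}, the number of such $W$ divided by $|L'_W|$ is $\ll p^{-m}$. The average over $W$ of the right side of \eqref{poisson} is $\ll e^{-cn}$ by the same two computations, with Lemma \ref{lem-fiber}(3) in place of Lemma \ref{lem-fiber}(2). This finishes the proof.\qed

\section{Irreducible factors modulo primes}\label{sec-modp}

The purpose of this section is to convert Theorem \ref{thm-moments} into information on the factorization of $\chi_A$ modulo the primes of an admissible set $\cP$. We keep the constant $\theta$ of that theorem.

By a \emph{prime polynomial} we mean a monic irreducible $\pi\in\bF_p[t]$ for some specified $p\in\cP$. We write $|\pi|=p^{\deg\pi}$ and $\bF_\pi=\bF_p[t]/\pi$. Let $I_\pi$ be the indicator of the event that $\pi$ divides $\chi_A\bmod p$. For a set $S$ of prime polynomials put $I_S=\prod_{\pi\in S}I_\pi$.

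Let $D=(D_p)_{p\in\cP}$ be a tuple of monic squarefree polynomials $D_p\in\bF_p[t]$, and put $|D|=\prod p^{\deg D_p}$. We let $Y_D$ be the number of tuples $(W_p)$ in which $W_p\subset V_p$ is a non-degenerate submodule isomorphic to $\bF_p[t]/D_p$.

\begin{thm}\label{thm-div}
Assume that $\deg D_p\leq0.95\,\theta n$ for all $p$. Let $S$ be a set of prime polynomials of total degree at most $\theta n/40$, none of which divides the corresponding $D_p$. If $\sigma=\sum_{\pi\in S}|\pi|^{-1}\leq1$, then
\[
\bE[Y_DI_S]=\bigl(1+O(\sigma)+O(e^{-cn})\bigr)\,|D|^{-1}\prod_{\pi\in S}|\pi|^{-1}.
\]
The constant in $O(\sigma)$ is absolute.
\end{thm}

Taking all $D_p=1$ and $S=\{\pi\}$ gives the formula in the introduction.

\subsection{Proof of Theorem \ref{thm-div}}
Let $Z_\pi$ and $Z'_\pi$ be the numbers of submodules of $V_p$ isomorphic to $\bF_\pi$ and to $\bF_\pi^2$, respectively. These are the numbers of lines and of planes in the $\bF_\pi$-vector space $\ker\pi(A)$. We have
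\[
Z_\pi-|\pi|Z'_\pi\leq I_\pi\leq Z_\pi.
\]
Indeed, the left inequality is an equality when the kernel has dimension at most $2$, and in higher dimension there are at least as many planes as lines. It follows that
\begin{equation}\label{sandwich}
0\leq\prod_{\pi\in S}Z_\pi-I_S\leq\sum_{\pi\in S}|\pi|Z'_\pi\prod_{\pi'\in S\setminus\{\pi\}}Z_{\pi'}.
\end{equation}

The number of submodules isomorphic to $M$ is $|\operatorname{Aut}M|^{-1}\sum_GX(M,G)$, the sum being over the compatible forms. To count the non-degenerate submodules we restrict the sum to non-degenerate $G$. Submodules with coprime annihilators are orthogonal for any compatible form. Hence $X$ is multiplicative over direct sums of modules with coprime annihilators.

Thus Theorem \ref{thm-moments}(1) computes the expectation of $Y_D$ times each product of $Z$'s in \eqref{sandwich}. Its hypotheses hold, since the modules which occur have dimension at most $\theta n$ and the forms have corank at most $\theta n/20$. Up to a factor $1+O(e^{-cn})$, the answer is the product of the following contributions.

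The compatible forms on $M=\bF_p[t]/D_p$ are the forms $\ell(xy)$ with $\ell$ a linear functional. There are $|M|$ of them, and $|M^\times|=|\operatorname{Aut}M|$ are non-degenerate. So $Y_D$ contributes $|D|^{-1}$, and $Z_\pi$ contributes $(|\pi|-1)^{-1}$. The compatible forms on $\bF_\pi^2$ are the traces of the $|\pi|^3$ symmetric $\bF_\pi$-bilinear forms. So $Z'_\pi$ contributes
\begin{equation}\label{planes}
|\pi|^3\cdot|\pi|^{-2}/|GL_2(\bF_\pi)|\leq2|\pi|^{-3}.
\end{equation}
The theorem now follows from \eqref{sandwich}.\qed

\subsection{Small and repeated factors}

\begin{lemma}\label{lem-rough}
Let $4\leq u\leq\theta n/40$. Outside an event of probability $\ll1/u$, the following holds. For every monic divisor $f\in\bZ[t]$ of $\chi_A$ of degree $k\leq0.95\,\theta n$, there is a tuple $D$ of monic squarefree polynomials with
\[
Y_D\geq1\quad\text{and}\quad k-u^2\leq\deg D_p\leq k\ \text{ for all }p\in\cP.
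\]
\end{lemma}

\begin{proof}
For each $p\in\cP$ we discard the following events.
\begin{enumerate}
\item[(a)] $V_p$ has an isotropic submodule of dimension in $(u,\theta n]$.
\item[(b)] $V_p$ has a non-degenerate submodule $\bF_\pi^2$ with $u<\deg\pi\leq\theta n/2$.
\item[(c)] The sum of $I_\pi\deg\pi$ over $\pi\in\bF_p[t]$ with $\deg\pi\leq u$ exceeds $u^2/4$.
\end{enumerate}
The first two have probability $\ll3^{-u}$, by Theorem \ref{thm-moments} and \eqref{planes}. The sum in (c) has expectation $\ll u$ by Theorem \ref{thm-div}, so (c) has probability $\ll1/u$.

Let $V'$ be the sum of the primary components of $V_p$ for the $\pi$ with $\deg\pi\leq0.95\,\theta n$. It is non-degenerate. Every isotropic submodule of $V'$ has dimension at most $u$, for otherwise some term of its composition series would be as in (a).

Let $U$ be a maximal isotropic submodule of $V'$, and form $U^\perp$ inside $V'$. The module $U^\perp/U$ has no non-zero isotropic submodule. So all its submodules are non-degenerate, and it is semisimple. Each of its primary components is an anisotropic quadratic space over a finite field $\bF_\pi$, and hence has length at most $2$. Since $V'/U^\perp$ is dual to $U$, the characteristic polynomial of $V'$ is the product of a polynomial of degree at most $2u$ and a cubefree polynomial. By (c), the factors of $\chi_A\bmod p$ of degree at most $u$ have total degree at most $2u+u^2/2\leq u^2$, counted with multiplicity.

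Let $D_p$ be obtained from $f\bmod p$ by removing all factors of degree at most $u$. Its degree is in the required range. For $\pi\mid D_p$, the $\pi$-primary component of $V'$ has no non-zero isotropic submodule. As above, it is semisimple of length at most $2$, and its submodules are non-degenerate. If $\pi^2$ divided $D_p$ we would be in case (b). Hence $D_p$ is squarefree. Choosing a simple submodule for each $\pi\mid D_p$ and taking the orthogonal sum, we see that $Y_D\geq1$.
\end{proof}

\section{Factorization over the integers}\label{sec-Z}

We are ready to state and prove the main results.

\begin{thm}\label{thm-irred}
Assume that \eqref{flat} holds for a product $P$ of four distinct odd primes. Then $\chi_A$ is irreducible over $\bQ$ with probability tending to $1$ as $n\to\infty$.
\end{thm}

\begin{thm}\label{thm-linear}
For every probability measure $\mu$ on $\bZ$ which is not a point mass there is $c>0$ such that, with probability tending to $1$ as $n\to\infty$, every eigenvalue of $A$ has degree at least $cn$ over $\bQ$.
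\end{thm}

Both are consequences of the next two propositions. By a divisor of $\chi_A$ we mean a monic divisor in $\bZ[t]$.

\begin{prop}\label{prop-large}
Let $\cP$ be an admissible set of four primes, and let $\theta$ be as in Theorem \ref{thm-moments}. For $x\geq1$, the probability that $\chi_A$ has a divisor of degree $k$ with $x\leq k<2x$ and $k\leq0.95\,\theta n$ is $\ll x^{-c}$.
\end{prop}

\begin{prop}\label{prop-small}
For each fixed $k_0$, the probability that $\chi_A$ has a non-constant divisor of degree at most $k_0$ tends to $0$.
\end{prop}

Let us deduce the theorems. We sum the bound of Proposition \ref{prop-large} over $x=2^ik_0$, $i\geq0$, and use Proposition \ref{prop-small}. The probability that $\chi_A$ has a non-constant divisor of degree at most $0.95\,\theta n$ then has upper limit $\ll k_0^{-c}$. Since $k_0$ is arbitrary, this probability tends to $0$. Admissible sets of four primes always exist, so Theorem \ref{thm-linear} follows. In the situation of Theorem \ref{thm-irred} we have $0.95\,\theta>1/2$, and a reducible $\chi_A$ has a non-constant divisor of degree at most $n/2$. This gives Theorem \ref{thm-irred}.

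\subsection{Proof of Proposition \ref{prop-large}}
We may assume that $x$ is large and that $x\leq n$. Put
\[
u=x^{1/200},\qquad y=x^{199/200},\qquad\lambda=\log(y/u)=0.99\log x.
\]
Let $\Pi$ be the set of prime polynomials, over all four primes, with degree in $(u,y]$. By the prime polynomial theorem,
\[
\Lambda:=\sum_{\pi\in\Pi}|\pi|^{-1}=4\lambda+O(1).
\]
Put $\omega=\sum_{\pi\in\Pi}I_\pi$ and $J=2\lceil5\Lambda\rceil$. A set $S\subset\Pi$ with $|S|\leq J$ has total degree at most $Jy\leq\min\{x-u^2,\theta n/40\}$, and it has $\sigma\leq J3^{-u}$. Thus Theorem \ref{thm-div} applies to it, with relative error $O(x^{-4})$.

We first bound $\omega$. Let $j=\lfloor\Lambda/100\rfloor$. Theorem \ref{thm-div} gives $\bE\binom\omega j\ll\Lambda^j/j!$. If $\omega>1.02\Lambda$, then $\binom\omega j\geq(1.01\Lambda)^j/j!$. Therefore
\[
\Pr(\omega>1.02\Lambda)\ll1.01^{-j}\ll x^{-c}.
\]
Together with Lemma \ref{lem-rough}, this shows that the probability in the proposition is at most
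\begin{equation}\label{firstmoment}
O(x^{-c})+2^{1.02\Lambda}\sum_k\sum_D\bE[Y_D2^{-\omega}].
\end{equation}
Here $k$ runs over the degrees allowed in the proposition, and $D$ runs over the tuples of monic squarefree polynomials with $k-u^2\leq\deg D_p\leq k$.

We estimate the last sum by Brun's pure sieve. Let $e_j$ denote the elementary symmetric polynomials. Since $J$ is even, for numbers $a_\pi\in[0,1]$ we have
\begin{equation}\label{bonf}
\prod_\pi(1-a_\pi)\leq\sum_{j\leq J}(-1)^je_j(a)\leq\prod_\pi(1-a_\pi)+e_{J+1}(a).
\end{equation}

Fix $D$. Let $\omega(D)$ be the number of $\pi\in\Pi$ which divide $D$, and let $\Pi'$ be the set of the other $\pi\in\Pi$. Then
\[
Y_D2^{-\omega}=2^{-\omega(D)}\,Y_D\prod_{\pi\in\Pi'}(1-I_\pi/2).
\]
We apply the left inequality of \eqref{bonf} with $a_\pi=I_\pi/2$ and take expectations by Theorem \ref{thm-div}. We then apply the right inequality with $a_\pi=1/(2|\pi|)$. The result is
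\begin{multline*}
|D|\cdot\bE\Bigl[Y_D\prod_{\pi\in\Pi'}(1-I_\pi/2)\Bigr]\\
\leq\prod_{\pi\in\Pi'}\Bigl(1-\frac1{2|\pi|}\Bigr)+\frac{(\Lambda/2)^{J+1}}{(J+1)!}+O(x^{-4}e^{\Lambda/2}).
\end{multline*}
The sum of $|\pi|^{-1}$ over $\Pi\setminus\Pi'$ is at most $8x3^{-u}\ll1$, so the first term is $\ll e^{-\Lambda/2}$. The second is at most $(e/20)^{10\Lambda}\leq e^{-\Lambda}$. The third is $\ll e^{-\Lambda/2}$, since $e^\Lambda\ll x^4$. Thus
\begin{equation}\label{sieve1}
\bE[Y_D2^{-\omega}]\ll e^{-\Lambda/2}\,2^{-\omega(D)}|D|^{-1}.
\end{equation}

Next fix the four degrees $\deg D_p$, each of which is at least $x-u^2$. The sum of $2^{-\omega(D)}|D|^{-1}$ over $D$ is at most the expectation of $2^{-\omega(D)}$ for independent uniform monic polynomials of these degrees. For $S\subset\Pi$ with $|S|\leq J$, the probability that all members of $S$ divide these polynomials is exactly $\prod_{\pi\in S}|\pi|^{-1}$. The same use of \eqref{bonf} gives
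\begin{equation}\label{sieve2}
\sum_D2^{-\omega(D)}|D|^{-1}\ll e^{-\Lambda/2}.
\end{equation}

There are $\ll xu^8=x^{1.04}$ choices for $k$ and the four degrees. By \eqref{sieve1} and \eqref{sieve2}, the second term of \eqref{firstmoment} is
\[
\ll x^{1.04}\,e^{-(1-1.02\log2)\Lambda}\ll x^{1.04-3.96(1-1.02\log2)}\leq x^{-0.1}.
\]
This proves the proposition.\qed

\subsection{Proof of Proposition \ref{prop-small}}
Fix $r\geq1$. For each large $Q$ choose an admissible set $\{p_1,\ldots,p_r\}$ of primes greater than $Q$. Let $X_i$ be the number of distinct irreducible factors of $\chi_A\bmod p_i$ of degree at most $k_0$. If $\chi_A$ has a non-constant divisor of degree at most $k_0$, then all the $X_i$ are positive.

As $p\to\infty$, the sum of $|\pi|^{-1}$ over the prime polynomials $\pi\in\bF_p[t]$ of degree at most $k_0$ tends to $h=1+\frac12+\cdots+\frac1{k_0}$, and each term is at most $1/p$. We apply Theorem \ref{thm-div} with all $D_p=1$, recalling that the constant in $O(\sigma)$ is absolute. For fixed $j_1,\ldots,j_r$ we obtain
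\[
\lim_{Q\to\infty}\ \limsup_{n\to\infty}\ \Bigl|\bE\prod_i\binom{X_i}{j_i}-\prod_i\frac{h^{j_i}}{j_i!}\Bigr|=0.
\]
The limits are the binomial moments of $r$ independent Poisson variables of mean $h$. By the method of moments,
\[
\limsup_{Q\to\infty}\ \limsup_{n\to\infty}\ \Pr(X_1>0,\ldots,X_r>0)\leq(1-e^{-h})^r.
\]
The probability in the proposition depends on neither $Q$ nor $r$. Letting $r\to\infty$ we see that it tends to $0$.\qed

\section{Examples and a conjecture}\label{sec-ex}

In this last section we check condition \eqref{flat} for some standard models, and we state what remains open. We take $P=3\cdot5\cdot7\cdot11=1155$.

\begin{example}[Intervals]
Let $\mu$ be uniform on $H$ consecutive integers. For $1\leq\xi\leq577$ we have
\[
|\hat\mu(\pm\xi/P)|\leq\frac1{H\sin(\pi\xi/P)}\leq\frac{P}{2H\xi}.
\]
The sum in \eqref{flat} is therefore at most $(P/H)\sum_{\xi\leq577}1/\xi<8100/H$. So Theorem \ref{thm-irred} applies for every $H\geq10^6$. We have not tried to optimize this bound.
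\end{example}

\begin{example}[Sums of independent matrices]
Replacing $\mu$ by its $\ell$-th convolution power replaces $\hat\mu$ by $\hat\mu^\ell$, so any admissible set becomes flat for large $\ell$. Hence for every $\mu$ there is $\ell_0$ such that, for each fixed $\ell\geq\ell_0$, the sum of $\ell$ independent copies of $A$ has irreducible characteristic polynomial with probability tending to $1$.

For the adjacency matrix of the random graph $G(n,1/2)$ we have $|\hat\mu(x)|=|\cos\pi x|\leq e^{-\pi^2x^2/2}$ when $|x|\leq1/2$. With $\ell\geq2\cdot10^6$, the sum in \eqref{flat} is at most $2\sum_{\xi\geq1}e^{-7\xi^2}<1/100$. Thus we may take $\ell_0=2\cdot10^6$.
\end{example}

\begin{example}[Graphs and sign matrices]
Theorem \ref{thm-linear} applies to symmetric sign matrices, and to the adjacency matrix of $G(n,q)$ for any fixed $0<q<1$. With probability tending to $1$, the characteristic polynomial has a bounded number of irreducible factors, each of degree at least $cn$.
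\end{example}

One expects this number to be $1$. The following statement is the general form of the question raised in \cite{E}.

\begin{conjecture}
The conclusion of Theorem \ref{thm-irred} holds for every $\mu$ which is not a point mass.
\end{conjecture}

By \S\ref{sec-modp} and \S\ref{sec-Z}, it would be enough to prove Theorem \ref{thm-moments} with $\theta=0.55$ for one admissible set of four primes. Our proof of that theorem bounds the terms of \eqref{poisson} in absolute value, and for a measure supported on two points it gives only a small value of $\theta$.

\begin{thebibliography}{FJSS}

\bibitem[BK]{BK} L. Bary-Soroker and G. Kozma, \emph{Irreducible polynomials of bounded height}, Duke Math. J. 169 (2020).

\bibitem[BKK]{BKK} L. Bary-Soroker, D. Koukoulopoulos and G. Kozma, \emph{Irreducibility of random polynomials: general measures}, Invent. Math. 233 (2023).

\bibitem[CVX]{CVX} T.-H. Chen, K. Vilonen and T. Xue, \emph{Hessenberg varieties, intersections of quadrics, and the Springer correspondence}, Adv. Math. 373 (2020).

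\bibitem[CY]{CY} G. Cheong and M. Yu, \emph{The distribution of the cokernel of a polynomial evaluated at a random integral matrix}, preprint (2023).

\bibitem[E]{E} S. Eberhard, \emph{The characteristic polynomial of a random matrix}, Combinatorica 42 (2022).

\bibitem[FJSS]{FJSS} A. Ferber, V. Jain, A. Sah and M. Sawhney, \emph{Random symmetric matrices: rank distribution and irreducibility of the characteristic polynomial}, Math. Proc. Cambridge Philos. Soc. 174 (2023).

\bibitem[LMN]{LMN} K. Luh, S. Meehan and H. H. Nguyen, \emph{Some new results in random matrices over finite fields}, J. London Math. Soc. 103 (2021).

\bibitem[OW]{OW} S. O'Rourke and P. M. Wood, \emph{Low-degree factors of random polynomials}, J. Theoret. Probab. 32 (2019).

\bibitem[PPR]{PPR} R. Pemantle, Y. Peres and I. Rivin, \emph{Four random permutations conjugated by an adversary generate $S_n$ with high probability}, Random Structures Algorithms 49 (2016).

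\bibitem[W]{W} M. M. Wood, \emph{The distribution of sandpile groups of random graphs}, J. Amer. Math. Soc. 30 (2017).

\end{thebibliography}

\end{document}
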